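\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\mcal}{\mathcal}
\newcommand{\mbf}{\mathbf}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ga}{\pi_1^{\mathrm{alg}}}
\newcommand{\gtop}{\pi_1^{\mathrm{top}}}
\newcommand{\gtemp}{\pi_1^{\mathrm{temp}}}
\newcommand{\Qb}{\overline{\mbf Q}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Isom}{Isom}

\begin{document}

\title[A simply connected surface with infinite tempered group]
{Coverings in $p$-adic analytic geometry and braid groups:\\
An algebraically simply connected surface with infinite tempered fundamental group}
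\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The algebraic fundamental group of a smooth $p$-adic variety is the profinite completion of its tempered fundamental group. We show that completion can destroy the whole group: for every prime $p\geq5$, there is a smooth projective surface over $\mbf C_p$ which has no nontrivial finite \'etale cover, but whose Berkovich space has infinite fundamental group. We start from a gerbe on a Shimura surface which is split by an infinite $p$-adic cover and by no finite \'etale cover, and we study the monodromy of double covers of the curves of a pencil on that surface.
\end{abstract}
\maketitle

\section*{Introduction}

The fundamental group of a complex variety governs all its covers, whereas Grothendieck's algebraic fundamental group only retains the finite ones. For a smooth variety $X$ over $\mbf C_p$, the role of the first group is played by the \emph{tempered fundamental group} $\gtemp(X)$ of Y.~Andr\'e \cite{andre}. It is built from the finite \'etale covers of $X$ and from the topological covers of their Berkovich spaces. Its profinite completion is $\ga(X)$, and it surjects onto the fundamental group $\gtop(X^{\an})$ of the Berkovich space of $X$.

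For curves and abelian varieties, the map $\gtemp(X)\to\ga(X)$ is injective \cite[III.2]{andre}. The tempered group is then a dense subgroup of the algebraic one, whose position reflects the reduction of $X$ and of its covers. This is the situation in S.~Mochizuki's work on curves \cite{mochi}. It is also that of E.~Lepage's cospecialization homomorphisms for families of curves \cite{cosp1}, which relate the prime-to-$p$ tempered groups of two fibers and induce isomorphisms of their pro-$(p')$ completions. These homomorphisms were extended to higher dimension in \cite{cosp2}, but there it is much less clear how far the algebraic group controls the tempered one.

The first question to settle is whether a variety without finite covers can have infinite ones. The main result of this paper is that it can.

\begin{thm}[th. \ref{main}]\label{intro1}
Let $p\geq5$ be a prime. There is a smooth projective connected surface $X$ over $\mbf C_p$, defined over $\Qb$, such that $\ga(X)=1$ and such that $\gtemp(X)=\gtop(X^{\an})$ is infinite.
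\end{thm}

In particular, the tempered fundamental group need not inject into the algebraic one. It can be an infinite discrete group with no nontrivial finite quotient and no nontrivial finite dimensional linear representation.

\medskip

The analogous question over $\mbf C$, raised by J.~Koll\'ar, was recently answered by W.~Hu and P.~Wu \cite{HW}. Like D.~Toledo \cite{toledo}, they use central extensions of arithmetic groups that are not residually finite, a phenomenon discovered by P.~Deligne \cite{deligne}. They prove that their group is infinite by means of a metric of nonpositive curvature on a complex orbifold. This gives no $p$-adic cover, since Riemann's existence theorem only transports finite covers. Indeed, a variety defined over a number field has a contractible Berkovich space at every place of good reduction, whatever its complex fundamental group.

We shall also play an extension of Deligne's type against a meridian of odd order, but we need an extension that survives $p$-adically.

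\begin{thm}[th. \ref{gerbe}]
There are a smooth projective surface $W$ over $\Qb$, with finite first homology, and a line bundle $N$ on $W$ with the following properties. The bundle $N$ has no square root on any finite \'etale cover of $W$. The gerbe $\mcal W$ of square roots of $N$ has, over $\mbf C_p$, an \'etale Galois cover with discrete group on which the inertia group $\{\pm1\}$ acts faithfully.
\end{thm}

Here only one central element $z$ of $\pi_1(\mcal W)$ is lost in the finite quotients. To lose the whole group, we pass to a space of pairs $(C,D)$, where $C$ runs through a pencil on $W$ and $D$ is a reduced divisor on $C$ congruent to $N$ modulo $2$. The double cover of $C$ branched along $D$, twisted by the infinite cover of $\mcal W$, is an analytic curve. Its cohomology with coefficients in $\mbf F_3$ is a local system of infinite rank, which we extend to a compact orbifold $\mcal Y$.

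Half twists have order dividing $3$ in $\pi_1(\mcal Y)$. Using a presentation of $\Sp_{2h}(\mbf F_3)$ due to J.~Assion and B.~Wajnryb, we attach to each path $\gamma$ on $C$ an element $e(\gamma)$ of order dividing $3$ in any finite quotient of $\pi_1(\mcal Y)$. The group $\pi_1(\mcal W)$ permutes these elements, and $z$ acts by inversion. As there are finitely many of them, $z$ also acts trivially. Hence they are all trivial, and it follows that $\ga(\mcal Y)$ is finite. It then remains to replace the orbifold by a surface, and the \'etale cover by a topological one.

Our local system is an infinite rank, analytic version of the twisted Burau representations of Long and Moody \cite{long} and of Katz's middle convolution \cite{katz}. The elements $e(\gamma)$ lift the classical Eichler transformations. The passage from orbifolds to surfaces is adapted from \cite{OAI} and \cite{HW}.

\medskip

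Section \ref{sec1} contains the reductions from orbifolds to surfaces and from \'etale covers to topological covers. Section \ref{sec2} constructs the gerbe. Section \ref{sec3} bounds the finite covers of the space of divisors. Section \ref{sec4} constructs its infinite cover and proves theorem \ref{intro1}.

\section{Discrete covers}\label{sec1}

We fix a prime $p\geq5$ and embeddings of $\Qb$ into $\mbf C$ and $\mbf C_p$. Varieties and stacks are defined over $\Qb$. We write $\pi_1(X)$ and $H_1(X)$ for the fundamental group and the integral homology of $X(\mbf C)$, so that $\ga(X)$ is the profinite completion of $\pi_1(X)$. We write $X^{\an}$ for the Berkovich space over $\mbf C_p$. An \emph{orbifold} is a smooth proper connected Deligne--Mumford stack with trivial generic stabilizer and projective coarse space.

\subsection{Covers with discrete Galois group}

\begin{dfn}
Let $Q$ be a group. A \emph{$Q$-cover} of a variety $X$ is a torsor under the constant sheaf $Q$ for the \'etale topology of $X^{\an}$ in the sense of \cite{berket}. On a Deligne--Mumford stack, $Q$-covers are defined by descent from \'etale charts.
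\end{dfn}

Germs of finite \'etale covers at a point $x$ are equivalent to finite \'etale $\mcal H(x)$-algebras \cite[th. 3.4.1]{berket}. Thus a $Q$-cover is induced, locally for the Berkovich topology, from a finite Galois cover whose group is a subgroup of $Q$. It is a topological cover if and only if it has an $\mcal H(x)$-point above every $x$. On a stack, a $Q$-cover defines a homomorphism, up to conjugation, from the stabilizer of each $\Qb$-point to $Q$.

\begin{lem}\label{persist}
Let $h:Z\to\mcal Z$ be a finite surjective morphism from a smooth connected variety to an orbifold, which is surjective on $\pi_1$. If $\mcal T$ is a $Q$-cover of $\mcal Z$ and $h^*\mcal T$ is trivial, then $\mcal T$ is trivial.
\end{lem}
\begin{proof}
Let $\mcal T_0\subset\mcal T$ be the image of a section over $Z^{\an}$. Let $U$ be a connected analytic \'etale chart on which $\mcal T$ is constant. Since $h$ is finite and flat, $h^{-1}(U)$ has finitely many components, and each of them maps onto $U$. Hence $\mcal T_0$ is a connected finite \'etale cover. It is algebraic by the $p$-adic Riemann existence theorem \cite{lutke}. It has a section over $Z$, so it has degree one.
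\end{proof}

\subsection{From orbifolds to surfaces}

\begin{lem}\label{surface}
Let $\mcal Y$ be an orbifold of dimension at least $2$, and let $\mcal Z\subset\mcal Y$ be a closed suborbifold of dimension $1$. Let $\mcal T$ be a $Q$-cover of $\mcal Y$ whose restriction to $\mcal Z$ is nontrivial. There are a smooth projective connected surface $X$ and a morphism $X\to\mcal Y$, inducing an isomorphism on $\pi_1$, such that the pullback of $\mcal T$ to $X$ is nontrivial.
\end{lem}
\begin{proof}
We use the construction of \cite[lem. 7.1]{OAI} and \cite[\S5]{HW}. Let $P$ be the coarse space of the projective bundle attached to $(\mcal O\oplus T_{\mcal Y})^{\oplus3}$. It is a projective variety. The stabilizers of $\mcal Y$ act faithfully on $T_{\mcal Y}$, so the points of the bundle with nontrivial stabilizer have codimension at least $3$ in every fiber. Their complement is a smooth open subset $P^\circ\subset P$, and $\pi_1(P^\circ)=\pi_1(\mcal Y)$. In the same way, $\pi_1(P^\circ_{\mcal Z})=\pi_1(\mcal Z)$.

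By the quasi-projective Lefschetz theorem \cite[II.1.2]{GM}, a general complete intersection curve $Z$ in the closure of $P^\circ_{\mcal Z}$ lies in $P^\circ_{\mcal Z}$, is smooth and connected, and $\pi_1(Z)\to\pi_1(\mcal Z)$ is onto. The map $Z\to\mcal Z$ is finite and surjective, so $\mcal T$ is nontrivial on $Z$ by lemma \ref{persist}.

General hypersurfaces of large degree containing $Z$ cut out a surface $X\subset P^\circ$, which is smooth by \cite{AK}. The smooth complete intersection surfaces of these degrees that are contained in $P^\circ$ form a smooth proper family over a connected base. For the general member the map to $\pi_1(P^\circ)$ is an isomorphism, by the Lefschetz theorem. The same therefore holds for $X$.
\end{proof}

\subsection{From \'etale covers to topological covers}

\begin{prop}\label{topologize}
Let $\mcal T$ be a $Q$-cover of a smooth projective connected surface $X$. There are a smooth projective connected surface $X'$ and a finite surjective morphism $X'\to X$, inducing an isomorphism on $\pi_1$, such that the pullback of $\mcal T$ to $X'$ is a topological cover.
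\end{prop}
\begin{proof}
Let $x\in X^{\an}$. Choose a monic separable polynomial over $\mcal H(x)$, of degree at least $2$, each of whose roots generates a field over which the fiber of $\mcal T$ at $x$ has a point. By Krasner's lemma, we may assume that it comes from a polynomial $P$ whose coefficients are rational functions over $\Qb$, regular at $x$. Over a small affinoid neighborhood $U$ of $x$, the equation $P=0$ defines a finite \'etale cover that trivializes $\mcal T$.

On $U$, the coefficients of $P$ and the inverse of its discriminant are bounded. So there is an $\epsilon>0$ with the following property: over any complete extension of the residue field of a point of $U$, every monic polynomial of the same degree within distance $\epsilon$ of $P$ defines the same \'etale algebra as $P$. Choose such pairs $(U_i,P_i)$, $1\leq i\leq m$, with $X^{\an}=\bigcup U_i$.

We construct a tower $X_m\to\dots\to X_0=X$. Suppose that $X_{i-1}$ is smooth and finite over $X$. Write $P_i=\sum_{j=0}^k(a_j/a_k)T^j$, where the $a_j$ are sections of a very ample line bundle on $X_{i-1}$ and $a_k$ has no zero above $U_i$. Replace the $a_j$ by general sections $a'_j$ that are $p$-adically close enough to them, and put
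\[X_i=\Big\{\sum_j a'_jT_0^{k-j}T_1^j=0\Big\}\subset X_{i-1}\times\mbf P^1.\]
This is a smooth ample divisor in a threefold, so $\pi_1(X_i)=\pi_1(X_{i-1})$. It is finite over $X_{i-1}$, because three general sections have no common zero. The residue field of a point of $X_i^{\an}$ above $U_i$ contains a root of $\sum(a'_j/a'_k)T^j$. It therefore contains a root of $P_i$, and $\mcal T$ has a point over it. The surface $X'=X_m$ has the required properties.
\end{proof}

\section{A gerbe on a Shimura surface}\label{sec2}

\subsection{Quaternionic Shimura surfaces}

Let $F$ be a real quadratic field in which $p$ splits, and let $B$ be the quaternion algebra over $F$ ramified exactly at the two places above $p$. Let $\mathrm{Sh}$ be the Shimura surface of $B^\times$, with a level that is maximal at $p$ and sufficiently small away from $p$. We will use three known facts.
\begin{enumerate}[(S1)]
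\item Every component of $\mathrm{Sh}(\mbf C)$ is the quotient of the bidisc by a torsion free irreducible cocompact lattice. Its canonical bundle is therefore ample, and its connected finite \'etale covers have finite $H_1$ by the normal subgroup theorem \cite{margulis}.
\item Every component of $\mathrm{Sh}^{\an}$ is of the form $\Gamma\backslash(\Omega\times\Omega)$, where $\Omega=\mbf P^{1,\an}\setminus\mbf P^1(\mbf Q_p)$ and $\Gamma$ is a torsion free cocompact lattice in $\mathrm{PGL}_2(\mbf Q_p)^2$ \cite[\S5]{varsh}.
\item For almost all primes $\ell$ inert in $F$, the surface $\mathrm{Sh}$ has a smooth projective model at $\ell$ whose geometric special fiber contains smooth rational curves of self-intersection $-2\ell$. These are the components of the Goren--Oort divisors; see \cite{TX1}, and \cite[\S2]{TX2} for their normal bundles.
\end{enumerate}

\subsection{Roots of the canonical bundle}

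If $N$ is a line bundle on $W$, its square roots form a $\mu_2$-gerbe $\mcal W\to W$. We denote by $z$ the image of $-1\in\mu_2$ in $\pi_1(\mcal W)$, and also in the other groups to which $\mu_2$ will be mapped.

\begin{thm}\label{gerbe}
There are a smooth projective connected surface $W$ of general type and a line bundle $N$ on $W$ such that:
\begin{enumerate}[(i)]
\item $H_1(W)$ is finite;
\item $N$ has no square root on any connected finite \'etale cover of $W$, and $z$ is trivial in every finite quotient of $\pi_1(\mcal W)$;
\item for some group $Q$, the gerbe $\mcal W$ has a $Q$-cover for which the image $z\in Q$ of $-1$ is central and nontrivial.
\end{enumerate}
\end{thm}
\begin{proof}
Infinitely many primes $\ell\equiv3\pmod4$ are inert in $F$. Choose a component $W_0$ of $\mathrm{Sh}$ whose reduction contains a curve as in (S3) at places above infinitely many of these primes. By adjunction, the canonical bundle has degree $2\ell-2\equiv4\pmod8$ on such a curve.

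We claim that the canonical bundle of a finite \'etale cover of $W_0$ is never an eighth power. Otherwise, spread out $W_0$, the cover and the eighth root over a ring of $S$-integers. At almost all places, the resulting special fiber of $W_0$ is smooth with ample canonical bundle. It is then birational to the special fiber of (S3) by \cite{MM}, and it is isomorphic to it since both have the same $c_1^2$. The rational curve lifts to the \'etale cover, so that $8$ divides $2\ell-2$. This is a contradiction.

There is therefore a largest integer $a$ for which the canonical bundle of some connected finite \'etale cover $W$ of $W_0$ is of the form $N^{\otimes2^a}$. Then (i) holds by (S1), and $N$ has no square root on a finite \'etale cover. A finite Galois \'etale cover of $\mcal W$ on which $z$ acts nontrivially would be a finite \'etale cover of $W$ carrying a square root of $N$. This proves (ii).

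Let $m=2^{a+1}$, and let $\mcal W_0$ be the gerbe of $m$-th roots of the canonical bundle of $W_0$. There is a morphism $\mcal W\to\mcal W_0$ inducing the inclusion $\mu_2\subset\mu_m$. Write $W_0^{\an}=\Gamma\backslash(\Omega\times\Omega)$ and let $\omega=dx_1\wedge dx_2$. On the pullback of $\mcal W_0$ to $\Omega\times\Omega$, the $m$-th roots of $\gamma^*\omega$ form a $\mu_m$-torsor $S_\gamma$, on which the inertia group acts tautologically. The sheaf $\coprod_{\gamma\in\Gamma}S_\gamma$ descends to a sheaf $S$ of $\mu_m$-sets on $\mcal W_0^{\an}$.

Up to a constant, $\gamma^*\omega/\omega$ equals $(x_1-b_1)^{-2}(x_2-b_2)^{-2}$ with $b_i\in\mbf P^1(\mbf Q_p)$, a factor being omitted when $b_i=\infty$. On an affinoid domain of $\Omega$, the class of $x-b$ modulo $m$-th powers of units is a locally constant function of $b$. Since $\mbf P^1(\mbf Q_p)$ is compact, this class takes finitely many values. Hence all the $S_\gamma$ are locally trivialized by one and the same \'etale cover, and $S$ is locally constant.

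Let $Q$ be the automorphism group of the $\mu_m$-set $\Gamma\times\mu_m$. Then $\Isom_{\mu_m}(\Gamma\times\mu_m,S)$ is a $Q$-cover of $\mcal W_0$, and its pullback to $\mcal W$ satisfies (iii).
\end{proof}

We keep $W$, $N$, $\mcal W$ and this $Q$-cover for the rest of the paper.

\section{Finite covers of a space of divisors}\label{sec3}

In this section we only use the complex topology. The main result is theorem \ref{finite}.

\subsection{The space of divisors}\label{space}

Choose a Lefschetz pencil $(C_c)_{c\in\mbf P^1}$ on $W$ all of whose members are irreducible. Its smooth members have genus $g\geq2$, and its vanishing cycles are nonseparating. Let $f:\widetilde W\to\mbf P^1$ be the corresponding fibration, and let $S^\circ\subset\mbf P^1$ be the set of its regular values.

Multiplying $N$ by a square does not change $\mcal W$. We may thus assume that $N=N_0\otimes A^{\otimes2}$, where $A$ and $N_0$ are very ample,
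\[n':=A\cdot C_c>2g,\qquad n:=N_0\cdot C_c\geq2g+10,\]
and $H^0(W,N_0)\to H^0(C_c,N_0)$ is surjective for all $c$.

\begin{dfn}
Let $Y^\circ$ be the variety of triples $(c,D,D')$, where $c\in S^\circ$, $D$ is a reduced effective divisor of degree $n$ on $C_c$, and $D'$ is an effective divisor of degree $n'$ such that $D+2D'$ belongs to the linear system of $N|_{C_c}$. We put $\Pi=\pi_1(Y^\circ)$.
\end{dfn}

The variety $Y^\circ$ is a bundle of projective spaces over the finite \'etale cover of the space of pairs $(c,D)$ that parametrizes the square roots of $N(-D)$. It is smooth and connected. If $(c,D,D')$ is a base point and $C=C_c$, there is an exact sequence
\[1\to\Pi_C\to\Pi\to\pi_1(S^\circ)\to1,\qquad
\Pi_C=\ker\big(B_n(C)\to H_1(C)/2\big).\]
Here $B_n(C)$ is the braid group of $C$. We identify it with the group of mapping classes of $(C,D)$ that become trivial when $D$ is forgotten \cite[ch. 9]{FM}. The group $\Pi$ acts on $\Pi_C$ through its monodromy in the mapping class group of $(C,D)$.

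A section of $N|_C$ with divisor $D+2D'$ makes $\mcal O(D')$ a square root of $N$ on $C\setminus D$. This gives a map $C\setminus D\to\mcal W|_C$, which varies continuously along paths in $Y^\circ$. The group
\[\tilde\pi_C=\pi_1(\mcal W|_C)\]
is a central extension of $\pi_1(C)$ by $\{1,z\}$. The map $\pi_1(C\setminus D)\to\tilde\pi_C$ is surjective and sends a small loop around any point of $D$ to $z$. We denote by $[\gamma]$ the homotopy class in $\mcal W|_C$ of a path $\gamma$ in $C\setminus D$.

We will use four kinds of algebraic arcs, with parameter $\epsilon$, which leave $Y^\circ$ at $\epsilon=0$. In each of them $D'$ is cut out by a fixed general section of $A$, and $D$ by a section $s_\epsilon$ of $N_0$.
\begin{itemize}
\item[$(\alpha_k)$] For $k=2$ and $k=5$: the curve $C$ is fixed and $s_\epsilon=s_0-\epsilon s_1$. The section $s_0|_C$ has one zero of order $k$, at which $s_1$ does not vanish, and its other zeros are simple.
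\item[$(\beta_c)$] For each critical value $c$: the parameter $\epsilon$ is a coordinate of $\mbf P^1$ at $c$, and $s_\epsilon$ is the restriction of a fixed general section on $W$.
\item[$(\beta'_c)$] The same, with a section that is general among those vanishing at the node of $C_c$.
\end{itemize}
We also write $\alpha_k,\beta_c,\beta'_c$ for the conjugacy classes in $\Pi$ of small loops around $\epsilon=0$.

In the standard generators of the braid group of a disc containing $k$ points of $D$, one has $\alpha_k=\sigma_1\cdots\sigma_{k-1}$. Any two such discs are exchanged by a braid. This braid can be chosen in $\Pi_C$, since one can correct its homology class by moving one of the remaining points outside the disc. The same holds for ordered couples of disjoint discs containing two points each.

\subsection{Half twists of order three}

The double cover of a disc branched at $2h+1$ points has genus $h$. The braid group $B_{2h+1}$ acts on its homology with coefficients in $\mbf F_3$, and half twists act by transvections.

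\begin{thm}[Assion, Wajnryb]\label{assion}
For $h\geq2$, this action induces an isomorphism
\[B_{2h+1}/\langle\!\langle\sigma_1^3,\ (\sigma_1\sigma_2\sigma_3\sigma_4)^{10}\rangle\!\rangle\simeq\Sp_{2h}(\mbf F_3).\]
\end{thm}

More precisely, by \cite{assion} and \cite{wajnryb}, the map to $\Sp_{2h}(\mbf F_3)$ is onto and its kernel is normally generated by elements of $B_5$. By \cite{coxeter}, the group $B_5/\langle\!\langle\sigma_1^3\rangle\!\rangle$ is $\mbf Z/3\times\Sp_4(\mbf F_3)$. Its center is generated by the full twist $(\sigma_1\sigma_2\sigma_3\sigma_4)^5$, whose square therefore generates the factor $\mbf Z/3$.

Let $\rho:\Pi_C\to G$ be a homomorphism to a finite group that kills $\alpha_2^3$ and $\alpha_5^{10}$. On the braid group of any disc containing $2h+1\geq5$ points of $D$, it factors through $\Sp_{2h}(\mbf F_3)$.

Let us call \emph{pair} a closed disc in $C$ containing exactly two points of $D$, both in its interior, together with a base point on its boundary. A \emph{band} between two disjoint pairs $u$ and $v$ is an embedded arc $\gamma$ joining their base points, whose interior avoids $u\cup v\cup D$. Let $T_u$, $T_v$ and $T_\gamma$ be the Dehn twists about the boundaries of regular neighborhoods of $u$, $v$ and $u\cup\gamma\cup v$. These are commuting elements of $\Pi_C$. We put
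\[e(\gamma)=\rho(T_\gamma T_u^{-1}T_v^{-1})\in G.\]

Suppose that $u\cup\gamma\cup v$ lies in a disc containing $2h+1\geq5$ points of $D$. In the double cover, let $a$ be the class of a lift of $\partial u$. Let $b$ be the class of the lift of $\partial v$ that is joined to it by a lift of $\gamma$. Then $T_u,T_v,T_\gamma$ act by the squares of the transvections along $a,b,a+b$. Hence, with a suitable sign convention for the intersection form, $e(\gamma)$ is the image in $G$ of the Eichler transformation
\begin{equation}\label{eichler}
E(a,b):x\mapsto x+\langle x,a\rangle b+\langle x,b\rangle a.
\end{equation}
This is an element of order $3$ of $\Sp_{2h}(\mbf F_3)$, and $E(a,-b)=E(a,b)^{-1}$.

\begin{lem}\label{slide}
Let $\gamma,\gamma'$ be bands between $u$ and $v$ that are isotopic relative to $u\cup v$, the isotopy being allowed to cross the other points of $D$. Then either $[\gamma']=[\gamma]$ and $e(\gamma')=e(\gamma)$, or $[\gamma']=z[\gamma]$ and $e(\gamma')=e(\gamma)^{-1}$.
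\end{lem}
\begin{proof}
A generic isotopy crosses the points of $D$ one at a time. Each crossing takes place in a disc containing $u$, $v$, the band and one further point. It multiplies $[\gamma]$ by $z$, and it replaces $b$ by $-b$ in \eqref{eichler}.
\end{proof}

\begin{lem}\label{commute}
If $\gamma$ and $\eta$ are two bands between $u$ and $v$, then $\rho(T_\eta)$ commutes with $e(\gamma)$.
\end{lem}
\begin{proof}
The assertion is equivalent to the commutation of $e(\eta)$ and $e(\gamma)$. By lemma \ref{slide}, we may move the two bands across the other points of $D$. We can therefore assume that three of these points lie in a small disc which is disjoint from $u\cup v\cup\gamma\cup\eta$ and lies next to $\gamma$. Then this disc and $u\cup\gamma\cup v$ are contained in a disc $\Delta$ with exactly seven points of $D$.

In the small disc, let $w$ be a pair around the first two points and $w'$ a pair around the last two. They can be chosen so that lifts $d,d'$ of their boundaries satisfy $\langle d,d'\rangle=\pm1$. Choose in $\Delta$ a band $\gamma_1$ from $u$ to $w$ and a band $\gamma_2$ from $w'$ to $v$. The vectors $a$ and $b$ are orthogonal to each other and to $d,d'$. So $E(a,d)$ conjugates $E(d',b)$ into $E(d'\pm a,b)=E(d',b)E(a,b)^{\pm1}$. By theorem \ref{assion} applied to $\Delta$,
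\[[e(\gamma_1),e(\gamma_2)]=e(\gamma)^{\pm1}.\]

The twist $T_\eta$ fixes $u$ and $w$, so $\rho(T_\eta)$ conjugates $e(\gamma_1)$ into $e(T_\eta\gamma_1)$. When the two points of $v$ are forgotten, the curve defining $T_\eta$ becomes parallel to $\partial u$. Thus $T_\eta\gamma_1$ and $T_u\gamma_1$ are isotopic relative to $u\cup w$. Both have class $[\gamma_1]$, because a loop bounding a disc with an even number of points is trivial in $\tilde\pi_C$. By lemma \ref{slide},
\[e(T_\eta\gamma_1)=e(T_u\gamma_1)=e(\gamma_1).\]
In the same way, $\rho(T_\eta)$ commutes with $e(\gamma_2)$. It therefore commutes with $e(\gamma)$.
\end{proof}

\begin{prop}\label{kernel}
There is a unique normal subgroup $K$ of $\tilde\pi_C$ such that, for all bands $\gamma,\gamma'$ between $u$ and $v$,
\[e(\gamma)=e(\gamma')\iff[\gamma'][\gamma]^{-1}\in K.\]
It has finite index. If $z\in K$, then $\rho$ kills all half twists.
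\end{prop}
\begin{proof}
Let $M$ be the group of mapping classes of $C$ relative to $u\cup v$ that become trivial on the unmarked surface $C$; here the other points of $D$ are ignored. This is the framed pure braid group on two strands. It surjects onto $\pi_1(C)\times\pi_1(C)$, and the kernel $M_0$ is generated by $T_u$, $T_v$ and the twists $T_\eta$.

A regular neighborhood of $u\cup\gamma\cup v$ is a disc, so $M$ acts transitively on isotopy classes of arcs between $u$ and $v$. By dragging this disc around $C$, one sees that the stabilizer of the isotopy class of $\gamma$ surjects onto the stabilizer in $\pi_1(C)\times\pi_1(C)$ of its homotopy class. Consequently every homotopy class of paths in $C$ between the base points contains such arcs, and $M_0$ permutes their isotopy classes transitively.

Two bands that are homotopic in $C$ are thus related by isotopies as in lemma \ref{slide} and by the twists $T_u^{\pm1}$, $T_v^{\pm1}$, $T_\eta^{\pm1}$. These twists do not change $[\gamma]$. By lemma \ref{commute}, they do not change $e(\gamma)$ either. Hence $e$ is a well defined function on the set of homotopy classes of paths in $\mcal W|_C$ between the two base points, and
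\begin{equation}\label{inverse}
e(z[\gamma])=e([\gamma])^{-1}.
\end{equation}

Let $h$ be the braid that drags the disc $u$ along a loop $\lambda$ avoiding $v$ and the other points of $D$. Its class in $H_1(C)$ is $2\lambda$, so $h\in\Pi_C$. Since $\partial u$ is trivial in $\tilde\pi_C$, we have $[h\gamma]=[\lambda]^{-1}[\gamma]$. On the other hand, $e(h\gamma)=\rho(h)e(\gamma)\rho(h)^{-1}$. The classes $[\lambda]$ exhaust $\tilde\pi_C$. So the equivalence relation $e(\gamma)=e(\gamma')$ is invariant under left multiplication by $\tilde\pi_C$. By dragging $v$, it is also invariant under right multiplication. Its classes are therefore the cosets of a normal subgroup $K$, and there are at most $|G|$ of them.

If $z\in K$, then $e(\gamma)^2=1$ by \eqref{inverse}, and so $e(\gamma)=1$. For a disc with five points, the kernel of $\Sp_4(\mbf F_3)\to G$ then contains a noncentral element, so it is the whole group. Thus $\rho$ kills one half twist, and all the others are conjugate to it.
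\end{proof}

\subsection{Finite quotients}

\begin{thm}\label{finite}
Let $G$ be a finite quotient of $\Pi$ in which $\alpha_2^3$, $\alpha_5^{10}$ and all the $\beta_c^3$ and $(\beta'_c)^4$ are trivial. Then $\alpha_5$ is trivial in $G$, and $G$ is isomorphic to a quotient of the finite group $H_1(W)$.
\end{thm}
\begin{proof}
At each point of $Y^\circ$, proposition \ref{kernel} gives a subgroup $K\subset\tilde\pi_C$. It depends only on the kernel of $\Pi\to G$ and, a priori, on $(u,v)$. Its definition is compatible with parallel transport along paths in $Y^\circ$, when $u$ and $v$ are transported too. A loop along which $C$ stays fixed acts on $\tilde\pi_C$ by an inner automorphism, and such loops permute the choices of $(u,v)$ transitively. So $K$ does not depend on $(u,v)$, and it is invariant under parallel transport.

Consider the arc $(\beta_c)$, and let $\delta\subset C\setminus D$ be the vanishing cycle. The map $C\setminus D\to\mcal W$ extends to a Milnor ball around the node. So $[\delta]\in\tilde\pi_C$ is the vanishing cycle of the pencil on $\mcal W$. The monodromy of $\beta_c$ is the Dehn twist $t_\delta$. Choose $u,v$ away from $\delta$ and a band $\gamma$ crossing $\delta$ once. Since $\beta_c^3$ is trivial in $G$, we have $e(t_\delta^3\gamma)=e(\gamma)$. Therefore $[\delta]^3\in K$.

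The monodromy of $\beta'_c$ is supported in the Milnor annulus, which now contains two points of $D$. It becomes $t_\delta$ when they are forgotten. The same argument, with $u,v$ outside this annulus, shows that $\delta^4$ lies in the image of $K$ in $\pi_1(C)$. It follows that $[\delta]\in K\cup zK$. So $[\delta]^2\in K$, and finally $[\delta]\in K$.

The pullback of $\mcal W$ to $\widetilde W$ has a section over $\mbf P^1$, given by a base point of the pencil. By van Kampen's theorem, $\pi_1(\mcal W)$ is thus the quotient of $\tilde\pi_C$ by the normal subgroup generated by the vanishing cycles $[\delta]$. Hence $\tilde\pi_C/K$ is a finite quotient of $\pi_1(\mcal W)$. By theorem \ref{gerbe} (ii), $z\in K$. By proposition \ref{kernel}, all half twists are trivial in $G$, and so is $\alpha_5$.

In the quotient of $G$ by the image of $\Pi_C$, a loop around a critical value has order dividing both $3$ and $4$. So $\Pi_C$ surjects onto $G$. The quotient of $B_n(C)$ by the half twists is $\pi_1(\mathrm{Sym}^nC)=H_1(C)$. Therefore $G$ is a quotient of $2H_1(C)\simeq H_1(C)$. As $G$ is abelian, the monodromy of the pencil acts trivially on this quotient. The coinvariants of the monodromy are the quotient of $H_1(C)$ by the vanishing cycles, which is $H_1(W)$.
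\end{proof}

\section{Infinite covers of the space of divisors}\label{sec4}

\subsection{A family of infinite curves}

The divisor $D+2D'$ defines a morphism from $Y^\circ$ to the projective bundle of lines of $f_*N$ over $\mbf P^1$. Choose a smooth projective compactification $Y$ of $Y^\circ$ to which this morphism extends, and whose boundary is a strict normal crossing divisor. The finitely many arcs of \S\ref{space} are immersed in the projective bundle. After further blowups, we may thus assume that each of them meets the boundary transversally at a smooth point.

Let $\mcal C=Y\times_{\mbf P^1}\widetilde W$. Locally on $Y$, a generator of the tautological line is a section $s$ of $N$ on $\mcal C$. It has finitely many zeros on every fiber, since the fibers are irreducible and reduced. Consider the stack over $\mcal C$ of square roots of $N$ endowed with a section $y$ such that $y^2=s$. It maps to $\mcal W$. Let $\mcal E$ be the pullback to this stack of the $Q$-cover of theorem \ref{gerbe}.

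Since $z\neq1$ in $Q$, this is an analytic space with an action of $Q$. \'Etale locally on $\mcal C^{\an}$, it is
\[Q\times^{\{1,z\}}\{y^2=s\},\qquad z:y\mapsto-y.\]
Locally for the Berkovich topology of $\mcal C^{\an}$, it is induced from a finite cover with an action of a finite subgroup of $Q$.

Over $Y^\circ$, the normalization $\mcal E^\circ$ of $\mcal E$ is obtained by removing from $s$ the square of an equation of $D'$. It is a smooth family of analytic curves without boundary. Let $\phi$ be its projection to the base. We put
\[V=(R^1\phi_!\mbf F_3)^-,\]
where the exponent denotes the part on which $z$ acts by $-1$. If $s$ is multiplied by a unit, a square root of this unit identifies the old sheaf with the new one. The two square roots give opposite identifications. So $V$ is globally defined up to sign.

\begin{lem}\label{pieces}
Every point of $Y^{\an}$ has a connected \'etale neighborhood $U$ such that $\mcal E_U$ has a locally finite $Q$-invariant open cover $(\mcal E_i)_{i\in I}$ with the following properties.
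\begin{enumerate}[(i)]
\item The group $Q$ acts on $I$ with finite stabilizers and finitely many orbits. Distinct members of one orbit are disjoint.
\item No three of the $\mcal E_i$ meet. Each of them meets the others along finitely many disjoint products of $U$ by an open annulus.
\item By gluing products of $U$ by an open disc along these annuli, one turns $\mcal E_i$ into a proper flat curve over $U$.
\end{enumerate}
\end{lem}
\begin{proof}
The geometric fiber of $\mcal C$ at the given point is a proper nodal curve. Its Berkovich space is the inverse limit of finite graphs onto which it retracts. Cover it by finitely many open subsets of $\mcal C^{\an}$ over which $\mcal E$ is induced from a finite cover. On the fiber, this cover is refined by the inverse image of an open cover of one of the graphs. We may assume that this graph contains the zeros of $s$ and the node, if there is one.

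Cut the graph at finitely many points of type $2$ in the interior of its edges. Choose them so that the closure of each piece lies in a member of the cover, and so that the two sides of each cut belong to different pieces. By the semistable reduction theorem for finite covers, we may also assume that each cut point has an annular neighborhood, free of zeros of $s$, whose inverse image in $\mcal E$ is a disjoint union of annuli.

These annuli extend to relative annuli over an \'etale neighborhood $U$. Indeed, a coordinate of an annulus can be replaced by any sufficiently close function. After shrinking the annulus, we may thus assume that the coordinate is defined on a neighborhood of it in $\mcal C_U$. The resulting map to $U\times\mbf G_m^{\an}$ is \'etale and injective along the annulus, with trivial residue extensions. It is therefore an open immersion near any compact subannulus. The same argument applies to one component of the inverse image in $\mcal E$, and then to the others by translation. If $\xi$ and $\xi'$ are the coordinates below and above, a relation $|\xi|=r|\xi'|^k$ holds on the fiber and persists near it. So the relative annuli above can be taken to be the components of the inverse images of those below.

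The complement in $\mcal C_U$ of slightly smaller relative open annuli is topologically proper over $U$. After shrinking $U$, the decomposition of its fiber into connected components extends to a decomposition into open and closed parts. Add to each part the adjacent annuli. Over each of the open sets thus obtained, $\mcal E$ is induced from a finite cover. The $Q$-translates of these finite covers are the $\mcal E_i$. Properties (i) and (ii) are clear. The space obtained in (iii) is flat, topologically proper and without boundary over $U$, hence proper.
\end{proof}

\begin{prop}\label{locfin}
Let $U$ be as in lemma \ref{pieces}, and let $U^\circ$ be the inverse image of $Y^{\circ,\an}$ in $U$. Then $V$ becomes constant on a finite \'etale cover of $U^\circ$.
\end{prop}
\begin{proof}
Over $U^\circ$, we replace the $\mcal E_i$ by their inverse images in $\mcal E^\circ$. Each of them is the complement of finitely many relative closed discs in a smooth proper curve. Since $p\neq3$, a closed disc has the $\mbf F_3$-cohomology of a point, and the direct images of $\mbf F_3$ by a smooth proper morphism are finite local systems \cite[cor. 6.2.3]{huber}. So the direct images with compact support of $\mbf F_3$ on $\mcal E_i$ are finite local systems. By the Mayer--Vietoris sequence, the same holds for every finite union of the $\mcal E_i$.

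Thus $V$ is a filtered colimit of finite local systems on the connected space $U^\circ$. It corresponds to a continuous action of the profinite group $\ga(U^\circ)$ on a discrete geometric stalk $V_0$, and this action commutes with $Q$. It is enough to prove that $V_0$ is finitely generated over $\mbf F_3[Q]$, since an open subgroup then fixes all the generators.

Let $E$ be the geometric fiber of $\mcal E^\circ$. Let $E_i$ be its pieces and $A_j$ the annuli along which they meet. There is a $Q$-equivariant exact sequence
\[\bigoplus_iH^1_c(E_i)\to H^1_c(E)\to\bigoplus_jH^2_c(A_j)\xrightarrow{\ \partial\ }\bigoplus_iH^2_c(E_i)\to H^2_c(E)\to0.\]
Each of the three direct sums is a finite sum of modules induced from finite representations of finite subgroups. It is therefore finitely presented.

The space $H^2_c(E)$ has a basis indexed by the connected components of $E$. Each component contains a point above $D$, and such a point is fixed by $z$. Hence $H^2_c(E)^-=0$. So $\partial^-$ is a surjection between finitely presented modules, and its kernel is finitely generated. It follows that $V_0=H^1_c(E)^-$ is finitely generated.
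\end{proof}

In particular, $V$ is locally constant. Since $Y^{\circ,\an}$ is connected, the sheaves $\Isom(V_0,V)/\{\pm1\}$ glue to a $Q'$-cover $\mcal T$ of $Y^\circ$, where
\[Q'=\GL(V_0)/\{\pm1\}.\]

\subsection{Local monodromy}

By proposition \ref{locfin}, $\mcal T$ is induced on each $U^\circ$ from a finite Galois cover whose group is a subgroup of $Q'$. By the analytic Abhyankar lemma in characteristic zero \cite[prop. 4.2.1]{DLLZ}, which rests on \cite{lutke}, such a cover extends to a finite Kummer \'etale cover of $U$. The order of its inertia is locally constant along the smooth part of the boundary. So each component $Y_j$ of the boundary has a well defined ramification index $r_j$.

Let $\mcal Y$ be the orbifold obtained from $Y$ by extracting an $r_j$-th root of each $Y_j$. The local finite covers extend to finite \'etale covers of $\mcal Y$. The gluing isomorphisms extend uniquely, by normality. Hence $\mcal T$ extends to a $Q'$-cover of $\mcal Y$, still denoted by $\mcal T$.

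\begin{prop}\label{orders}
The index $r_j$ of the component met by the arc $(\alpha_2)$, $(\alpha_5)$, $(\beta_c)$, $(\beta'_c)$ divides $3$, $10$, $3$, $4$ respectively. For $(\alpha_5)$ it is not equal to $1$.
\end{prop}
\begin{proof}
Restrict to a small disc in the arc, and let $T$ be a generator of the inertia group at $\epsilon=0$. Over the whole disc we use the partial normalization $y^2=s_\epsilon$ of $\mcal E$.

Let $\mcal E'$ be a finite union of pieces that is stable under $z$, and close up its ends with discs. Since $p\neq2$, an annulus stable under $z$ has a coordinate that is an eigenvector of $z$. So the action of $z$ can be extended to the discs. We obtain a proper flat curve with an involution, which is algebraic over the ring of functions of the base. The compactly supported cohomology of $\mcal E'$ is that of the complement of the centers of the added discs. We can therefore compute $T$ by semistable reduction and the Picard--Lefschetz formula. Since $V$ is the colimit of the anti-invariant parts of these cohomology groups, it is enough to bound the order of $T$ on each of them.

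For $(\alpha_2)$ and $(\beta_c)$, the special fiber has only nodes. Hence $(T-1)^2=0$, and $T^3=1$ in characteristic $3$.

For $(\alpha_5)$, the singularities have equation $y^2=x^5-\epsilon$. After extracting a tenth root of $\epsilon$, each of them is replaced in the semistable reduction by the curve of genus two $y^2=x^5-1$, attached at a single point. The new nodes give no vanishing cohomology, so $T^{10}=1$. On each of these curves, $z$ is the hyperelliptic involution and $T$ is an automorphism of order $10$. Its action on $H^1(-,\mbf F_3)$ has characteristic polynomial $\Phi_{10}$, so it is not $\pm1$. This $H^1$ is a subspace on which the cup product is nondegenerate. The cup product is compatible with enlarging $\mcal E'$, so this subspace injects into $V$. Hence $T$ is nontrivial in $Q'$.

For $(\beta'_c)$, the singularities have equations
\[x_1x_2=\epsilon,\qquad y^2=a_1x_1+a_2x_2+\text{terms of higher order},\qquad a_1a_2\neq0.\]
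After extracting a fourth root of $\epsilon$, each of them is replaced by the elliptic curve $x_1x_2=1$, $y^2=a_1x_1+a_2x_2$, attached at its two points at infinity. The involution $z$ fixes these two nodes and preserves their branches. So the vanishing cycles are invariant under $z$. The operator $T^4-1$ takes its values in their span and commutes with $z$. It therefore vanishes on the anti-invariant part.
\end{proof}

\subsection{The tempered fundamental group}

Recall that a cover is \emph{tempered} if it is an \'etale cover which becomes topological after pullback by a finite \'etale cover \cite[III.2.1]{andre}. If $\ga(X)=1$, the tempered covers of $X$ are just its topological covers. Since $X^{\an}$ is locally contractible for smooth $X$ \cite{berkcontr}, one then has $\gtemp(X)=\gtop(X^{\an})$.

\begin{thm}\label{main}
Let $p\geq5$. There is a smooth projective connected surface $X$ over $\Qb\subset\mbf C_p$ such that $\ga(X)=1$ and such that $\gtemp(X_{\mbf C_p})=\gtop(X^{\an})$ is an infinite finitely presented group. This group has no nontrivial finite quotient and no nontrivial finite dimensional linear representation over any field.
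\end{thm}
\begin{proof}
The group $\pi_1(\mcal Y)$ is the quotient of $\Pi$ by the $r_j$-th powers of the meridians of the $Y_j$. By proposition \ref{orders}, theorem \ref{finite} applies to all its finite quotients. So $\ga(\mcal Y)$ is finite, and $\alpha_5$ is trivial in it.

Let $\mcal Y'\to\mcal Y$ be the universal finite \'etale cover, and let $Y_j$ be the component met by the arc $(\alpha_5)$. The points of $\mcal Y'$ above a general point of $Y_j$ still have stabilizer $\mu_{r_j}$. This stabilizer injects into $Q'$, and $r_j>1$ by proposition \ref{orders}.

Take a general complete intersection curve in $Y$. It is transversal to the boundary and meets $Y_j$. Let $\mcal Z$ be a connected component of its inverse image in $\mcal Y'$. Then $\mcal Z$ is a suborbifold of dimension $1$ containing one of the points just described, so $\mcal T$ is nontrivial on $\mcal Z$.

By lemma \ref{surface}, there is a smooth projective surface $X_0$ with $\ga(X_0)=1$ that carries a nontrivial $Q'$-cover. By proposition \ref{topologize}, this cover becomes topological on a smooth surface $X$, finite over $X_0$, with $\pi_1(X)=\pi_1(X_0)$. By lemma \ref{persist}, it remains nontrivial on $X$. Thus $\ga(X)=1$ and $\gtop(X^{\an})\neq1$.

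Finite topological covers of $X^{\an}$ are algebraic. So $\gtop(X^{\an})$ has no nontrivial finite quotient, and in particular it is infinite. It is finitely presented, because $X^{\an}$ has the homotopy type of a finite complex \cite{HL}. Finitely generated linear groups are residually finite, so its linear representations are trivial.
\end{proof}

\begin{rem}
The surface $X$ has good reduction at almost all places. At such a place its Berkovich space is contractible \cite{berkcontr}, and its tempered fundamental group is trivial. At the chosen place above $p$, the tempered fundamental group shows that $X$ has no smooth proper model. Bad reduction is thus detected here by infinite covers, although there is no finite cover at all.

We do not claim that $X(\mbf C)$ is simply connected. The primes $2$ and $3$ are excluded because section \ref{sec4} uses double covers and coefficients in $\mbf F_3$.
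\end{rem}

\end{document}
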